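# A single-exponential bound on the chromatic number of graphs with no odd hole

Claude

*Autonomous unpublished manuscript*

**Abstract.** Scott and Seymour proved that a graph with no odd hole and clique number $\omega$ has chromatic number at most $2^{2^{\omega+2}}$. We remove one exponential, obtaining $2^{\omega^2/2+O(\omega\log\omega)}$. We obtain $2^{O(\omega\log\omega)}$ for the fractional chromatic number, and also for the chromatic number when all holes have length four. Finally, we disprove Hoàng's conjecture that graphs with no odd hole are perfectly divisible.

## 1. Introduction

A *hole* is an induced cycle of length at least four. A graph is *$\ell$-holed* if all its holes have length $\ell$. Cook et al. [1], motivated by Berge graphs and even-hole-free graphs, described the $\ell$-holed graphs for every $\ell\ge7$. Wang and Wu [2] deduced the optimal bound on $\chi$ in terms of $\omega$ for odd $\ell\ge7$. Much less is known about colouring $4$-holed graphs, and about the larger class of all graphs with no odd hole. The best previous results and the main conjectures are as follows; see [4], and [5] for a recent account.

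- Scott and Seymour [3] proved a conjecture of Gyárfás by showing that $\chi\le 2^{2^{\omega+2}}$ for graphs with no odd hole. To my knowledge, all previous bounds for this class are doubly exponential.
- Hoàng and McDiarmid [6] conjectured that such a graph, if it has an edge, can be partitioned into two sets of smaller clique number. This would give $\chi\le2^{\omega-1}$.
- For $4$-holed graphs, Sivaraman [7] proved $\chi\le2^{2^\omega}$. Scott and Seymour improved this to $10^{20}2^{\omega^2}$ (see [4]).
- Hoàng [8] conjectured that graphs with no odd hole are *perfectly divisible*: every induced subgraph with an edge has a vertex set that induces a perfect graph and meets all its maximum cliques. This would give $\chi\le\binom{\omega+1}{2}$.

Our main result is the following.

**Theorem 1.** There is an absolute constant $c$ such that every graph $G$ with no odd hole and clique number $\omega\ge2$ can be partitioned into at most $c\,\omega^32^\omega$ sets of clique number less than $\omega$. Consequently
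$$\chi(G)\le 2^{\omega^2/2+O(\omega\log\omega)}.$$

In two settings we get within a logarithmic factor of the exponent predicted by Hoàng and McDiarmid.

**Theorem 2.** Every graph with no odd hole has fractional chromatic number at most $2^{O(\omega\log\omega)}$.

**Theorem 3.** Every $4$-holed graph with clique number $\omega\ge2$ can be partitioned into $2\omega$ sets of smaller clique number. Consequently $\chi\le2^{\omega-1}\omega!$.

We also show that perfect divisibility cannot be used to go further.

**Theorem 4.** There is a graph with no odd hole that is not perfectly divisible.

We do not settle the Hoàng–McDiarmid conjecture, or the existence of a polynomial bound.

**Method.** The proof in [3] colours a breadth-first layer $C$ by first colouring the preceding layer $S$. This squares the bound each time $\omega$ increases. We avoid colouring $S$. We run a second breadth-first search inside $S$, use $C$ to control the parity of paths, and induct on $\omega(S)$. Each step costs a factor of only about two. The use of layers, private neighbours and a cograph recording parities comes from [3].

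## 2. Preliminaries

We identify vertex sets with the subgraphs they induce. Two disjoint sets are *complete* if all edges between them are present, and *anticomplete* if none are. We write $N_X(Y)$ for the set of vertices of $X$ with a neighbour in $Y$. The *layers* of a connected graph with a chosen root are the sets of vertices at each distance (*depth*) from the root.

A set $X$ *covers* a disjoint set $Y$ if every vertex of $Y$ has a neighbour in $X$. If $X$ is a minimal cover, each $x\in X$ has a *private neighbour* in $Y$, adjacent to no other vertex of $X$.

The *trace* of a vertex $v$ on a clique $Q\not\ni v$ is $N_Q(v)$. We use two observations repeatedly.

- If nonadjacent $u,v$ have traces that are incomparable under inclusion, there is an induced path $u\,y\,z\,v$ with $y,z\in Q$.
- If $X$ covers $Q$ and its members have pairwise comparable traces, some member of $X$ is complete to $Q$.

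We also use three standard facts.

- A *cograph* is a graph with no induced four-vertex path $P_4$. Cographs are perfect and have transitive orientations.
- If some edges of $G$ are oriented so as to form a strict partial order, then $V(G)$ can be partitioned into $\omega(G)$ sets containing no oriented edge. (Classify vertices by height.)
- Every digraph has a stable set from which every vertex can be reached by a directed path of length at most two (Chvátal and Lovász [9]).

Call $S$ an *even cover* of $C$ if $S$ covers $C$, and every induced path with both ends in $S$ and nonempty interior in $C$ has even length. In that case, if $S'\subseteq S$ covers $C'\subseteq C$, then $S'$ is an even cover of $C'$.

## 3. Sets with an even cover

For $s\ge1$, let $h(s)$ be the least number with the following property. Whenever $S$ is an even cover of $C$ in a graph with no odd hole, and $\omega(S)\le s$, the set $C$ can be coloured with $h(s)$ colours so that every monochromatic clique has a common neighbour in $S$. These colourings need not be proper.

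Nonadjacent vertices of $S$ have comparable traces on every clique of $C$. Hence $h(1)=1$.

**Lemma 5.** For $s\ge2$,
$$h(s)\le 2\bigl(h(s-1)+2s\,h(\lfloor s/2\rfloor)\bigr).$$
Consequently $h(s)=O(2^s)$.

*Proof.* Put $q=h(s-1)+2s\,h(\lfloor s/2\rfloor)$. Choose a root in each component of $S$ and divide that component into layers. Order all these layers linearly, so that depth increases within each component. For a layer $T$, let $C_T$ consist of the vertices of $C$ for which $T$ is the first layer containing a neighbour.

**Claim.** *$C_T$ can be coloured with $q$ colours so that every monochromatic clique has a common neighbour in $T$.*

If $T$ has depth at most one, then $\omega(T)\le s-1$ and the claim holds. Suppose $T$ has depth $j\ge2$. It suffices to colour each component $D$ of $C_T$.

Let $U=N_T(D)$. In the component of $S$ containing $T$, let $X$ be a minimal cover of $U$ in the layer of depth $j-1$. Let $A$ be the union of the layers of depth at most $j-2$ in that component. Then $A$ is connected, covers $X$, and is anticomplete to $U\cup D$. Also $X$ is anticomplete to $D$.

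For distinct $x,x'\in X$, fix an induced $x$–$x'$ path $R_{xx'}$ with interior in $A$. It is a single edge if $x,x'$ are adjacent. Take any
$$v\in N_U(x)\setminus N_U(x'),\qquad v'\in N_U(x')\setminus N_U(x),$$
and an induced $v$–$v'$ path $W$ with interior in $D$. Together with the edges $xv$ and $x'v'$, the two paths form a hole, so they have the same parity. Since $S$ is an even cover, $W$ is odd exactly when $v,v'$ are adjacent. Therefore:

$(*)$ The sets $N_U(x)\setminus N_U(x')$ and $N_U(x')\setminus N_U(x)$ are complete if $R_{xx'}$ is odd, and anticomplete if it is even.

Let $K$ be the graph on $X$ in which $xx'$ is an edge when $R_{xx'}$ is odd. Choose a private neighbour in $U$ for each vertex of $X$. By $(*)$, these private neighbours induce a copy of $K$, so $\omega(K)\le s$.

The graph $K$ is a cograph. Indeed, suppose $x_1x_2x_3x_4$ is an induced path of $K$, with private neighbours $v_1,\dots,v_4$. Then the path $x_1v_1v_2v_3v_4x_4$ and the even path $R_{x_1x_4}$ form an odd hole. So $X$ can be partitioned into $K$-stable sets $I_1,\dots,I_s$.

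By $(*)$, vertices that are nonadjacent in $K$ have comparable traces on every clique of $U$. Thus:

$(**)$ If a $K$-stable set covers a clique of $U$, one of its members is complete to that clique.

For each edge of $K$, one of the two complete sets in $(*)$ has clique number at most $s/2$. Orient $K$ so that
$$x\to x'\quad\text{implies}\quad \omega\bigl(N_U(x')\setminus N_U(x)\bigr)\le s/2.$$
By the Chvátal–Lovász theorem, there is a partition $X=X_0\cup X_1\cup X_2$ such that $X_0$ is $K$-stable and, for $i=1,2$, every vertex of $X_i$ has an in-neighbour in $X_{i-1}$. The set $U$ is the union of $U_0=N_U(X_0)$ and the $2s$ sets
$$U_{i,r}=N_U(X_i\cap I_r)\setminus N_U(X_{i-1})\qquad(i=1,2;\ 1\le r\le s).$$

By $(**)$, every clique of $U_0$ has a common neighbour in $X_0\subseteq S$. Hence $\omega(U_0)\le s-1$. Again by $(**)$, every clique of $U_{i,r}$ lies in $N_U(x')\setminus N_U(x)$ for some arc $x\to x'$. Hence $\omega(U_{i,r})\le s/2$.

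Assign each vertex of $D$ to one of these $2s+1$ sets in which it has a neighbour. Colour the resulting parts with disjoint palettes, using the definition of $h$. This uses at most $q$ colours and proves the claim.

Now give each vertex of $C_T$ the pair consisting of its colour from the claim and the parity of the depth of $T$. Let $Q$ be a nonempty monochromatic clique, and let $T$ be the last layer with $Q\cap C_T\ne\emptyset$. Choose $z\in Q\cap C_T$, and choose $v\in T$ complete to $Q\cap C_T$.

Let $y\in Q\cap C_{T'}$ for an earlier layer $T'$, and let $u\in T'$ be adjacent to $y$. The layers $T,T'$ are anticomplete, because their depths have the same parity. Also $z$ has no neighbour in $T'$. The path $u\,y\,z\,v$ cannot be induced, so $v$ is adjacent to $y$. Thus $v$ is complete to $Q$, and $h(s)\le2q$.

Finally, put $g(s)=\max_{1\le t\le s}2^{-t}h(t)$. The recurrence gives $g(s)\le(1+4s2^{-s/2})\,g(s-1)$. Since $\sum_s s2^{-s/2}$ converges, $g$ is bounded. ∎

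## 4. A parity lemma

The next lemma is a variant of the cograph theorem in [3, Section 4].

**Lemma 6.** Let $H$ be connected and let $X\subseteq V(H)$ be nonempty. Suppose that, for any two vertices of $X$, all induced paths between them have the same parity. Call the pair odd or even accordingly. Then $X$ can be partitioned into $2\omega(H)$ stable sets, on each of which the odd pairs form a cograph.

*Proof.* Replace $H$ by a minimal connected induced subgraph containing $X$. Then every vertex outside $X$ is a cutvertex. Moreover, for every cutvertex $a$, each component of $H-a$ meets $X$.

Let $a,b$ be distinct vertices of a block $B$. From each of them choose an induced path to $X$, possibly of length zero, that meets $B$ only in its first vertex. These two paths extend every induced $a$–$b$ path to an induced path between the same two vertices of $X$. So all induced $a$–$b$ paths have the same parity. Splitting paths at cutvertices shows that the same holds for every two vertices of $H$.

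Choose a root. The *parents* of a vertex are its neighbours in the preceding layer. An edge within a layer is *horizontal*.

The ends $u,v$ of a horizontal edge have the same parents. Otherwise, say $t$ is a parent of $u$ but not of $v$. Then $v\,u\,t$ extends to an induced path from $v$ to the root that is one edge longer than a shortest path, which is impossible.

Hence each component of a layer of positive depth has a common parent. It contains no induced $P_4$, since the ends would be joined by induced paths of lengths two and three. So each layer is $\omega(H)$-colourable. Classifying vertices by colour and parity of depth gives $2\omega(H)$ stable sets.

Define $J$ on $V(H)$ by joining $u,v$ when the induced $u$–$v$ paths have an odd number of horizontal edges. This is well defined, because the number of other edges has the parity of the difference in depth. On each of our stable sets, the edges of $J$ are exactly the odd pairs. It remains to prove that $J$ is a cograph.

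Suppose $v_1v_2v_3v_4$ is an induced path of $J$ with minimum sum of depths. Let $k$ be the largest of the four depths. Let $P_i$ be the set of parents of $v_i$ if $v_i$ has depth $k$, and let $P_i=\{v_i\}$ otherwise. For $i\ne j$ we have two facts.

(a) *If $a\in P_i\setminus P_j$ and $b\in P_j\setminus P_i$, then $v_iv_j\in E(J)$ if and only if $ab\in E(J)$.* Take an induced $a$–$b$ path whose interior vertices have depth at most $k-2$. Adding $v_i$ and $v_j$ where necessary gives an induced $v_i$–$v_j$ path with the same horizontal edges.

(b) *If $P_i\cap P_j\ne\emptyset$, then $v_iv_j\in E(J)$ if and only if $v_iv_j$ is a horizontal edge at depth $k$; in that case $P_i=P_j$.* Indeed, either one of $v_i,v_j$ is a parent of the other, or both have depth $k$ and they have a common parent.

In the rest of the proof, "complete" and "anticomplete" refer to $J$. By (a), disjoint sets $P_i,P_j$ are complete or anticomplete. By (a) and (b), if $P_i\ne P_j$, then $v_iv_j\in E(J)$ exactly when $P_i,P_j$ are disjoint and complete.

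It follows that the vertices $v_i$ with a given set $P_i$ have the same neighbours among the remaining vertices of the path. No set of two or three vertices of $P_4$ has this property. So the four sets $P_i$ are all equal or all distinct. If they are all equal, (b) gives an induced $P_4$ within a layer, which is impossible.

So they are all distinct, and consecutive ones are disjoint and complete. Suppose $a\in P_1\cap P_3$. Then $a\notin P_4$ and $a$ is complete to $P_4$. Since $v_1v_4\notin E(J)$, (a) forces $P_4\subseteq P_1$. But then $P_4$ is disjoint from and complete to $P_2$, a contradiction.

Thus $P_1,P_3$ are disjoint, and hence anticomplete. The same holds for $P_2,P_4$. Since $P_2$ is complete to $P_1$ and anticomplete to $P_4$, the sets $P_1,P_4$ are also disjoint, and hence anticomplete. Choosing one vertex from each $P_i$ gives an induced $P_4$ in $J$ with a smaller sum of depths, a contradiction. ∎

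## 5. Proof of Theorem 1

In this section and the next, $G$ has no odd hole and has clique number $\omega\ge2$. A set is *thin* if its clique number is less than $\omega$. It is *good* if each of its components is thin or has an even cover in $G$. Both properties are preserved by taking subsets, and by taking unions of pairwise anticomplete sets.

**Lemma 7.** $V(G)$ is the union of $8\omega^3$ good sets.

*Proof.* We may assume $G$ is connected. Choose a root, with layers $L_0,L_1,\dots$. The sets $L_0,L_1$ are thin, and $L_1$ is an even cover of $L_2$. Layers of the same parity are anticomplete. So it suffices to write each component $C$ of $L_k$, for $k\ge3$, as a union of $4\omega^3$ good sets.

Let $S=N_{L_{k-1}}(C)$. Let $X\subseteq L_{k-2}$ be a minimal cover of $S$, and let $A=L_0\cup\dots\cup L_{k-3}$. Choose a private neighbour $v_x\in S$ for each $x\in X$.

For nonadjacent $x,x'\in X$, take an induced path $x\,v_x\cdots v_{x'}\,x'$ whose remaining vertices lie in $C$. It forms a hole with every induced $x$–$x'$ path of $G[A\cup X]$. Hence Lemma 6 applies to $G[A\cup X]$ and $X$. Fix one of the $2\omega$ stable sets $I$ that it provides, and let $J$ be the cograph of odd pairs on $I$. Put $S_I=N_S(I)$.

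Closing paths through $A$ gives:

(1) An induced path with ends $x,x'\in I$ and interior in $S\cup C$ is odd if and only if $xx'\in E(J)$.

For distinct $v,w\in S$, all induced $v$–$w$ paths with interior in $C$ have the same parity. This is trivial if $v,w$ are adjacent, and otherwise follows by closing the paths through $A\cup L_{k-2}$. Call the pair $v,w$ odd or even accordingly. By (1):

(2) If $x,x'\in I$, $v\in N_S(x)\setminus N_S(x')$ and $w\in N_S(x')\setminus N_S(x)$, then the pair $v,w$ is odd if and only if $xx'\in E(J)$.

**Types.** Group the vertices of $I$ according to their neighbourhoods in $J$, and call the groups *types*. Each type is $J$-stable. Two distinct types are either complete or anticomplete in $J$, and we call them *joined* in the first case. This defines a cograph on the types. Fix a transitive orientation $\to$ of it.

If $x_1,x_2\in I$ have a common neighbour $v\in S$, they have the same type. To see this, note first that $x_1x_2\notin E(J)$, by (1). Let $x$ be a third vertex of $I$. If $x$ is adjacent to $v$, it is $J$-adjacent to neither $x_1$ nor $x_2$. Otherwise, by (2), it is $J$-adjacent to each of them exactly when the pair $v,v_x$ is odd.

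So each $v\in S_I$ has a well-defined type $a(v)$, namely that of its neighbours in $I$. We obtain:

(3) Two vertices of $S_I$ of different types form an odd pair if and only if their types are joined. Two nonadjacent vertices of the same type form an even pair.

If the two vertices have no common neighbour in $I$, this follows from (2). If they are nonadjacent and have one, it closes every induced path between them through $C$ into a hole.

**Splitting $S_I$.** Orient an edge $vw$ of $S_I$ from $v$ to $w$ when $a(v)\to a(w)$. By (3), every edge between different types is oriented.

This orientation is transitive. Suppose $v\to w\to u$, so that $a(v)\to a(u)$. Choose neighbours $x,x'\in I$ of $v,u$ respectively. If $v,u$ were nonadjacent, then $x\,v\,w\,u\,x'$ would be an even induced path, contrary to (1).

Hence $S_I$ can be partitioned into $\omega$ sets, none containing an edge between different types. Fix one such set $T$.

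**Splitting $N_C(T)$.** Fix any linear order of the types. For $y\in N_C(T)$, let $a(y)$ be the first type among its neighbours in $T$. Let $p(y)\in T$ be a neighbour of that type. Orient an edge $yz$ of $N_C(T)$ from $y$ to $z$ when $a(y)\to a(z)$.

This orientation is also transitive. Suppose $y\to z\to t$. The vertices $p(y),p(z),p(t)$ are pairwise nonadjacent and form odd pairs, so no two have a common neighbour in $C$. If $y,t$ were nonadjacent, then $p(y)\,y\,z\,t\,p(t)$ would be an even induced path, a contradiction.

Hence $N_C(T)$ can be partitioned into $\omega$ sets, none containing an edge between joined types. Fix one such set $E$. Let $E_1$ consist of the vertices of $E$ whose neighbours in $T$ all have the same type, and let $E_2=E\setminus E_1$.

**$E_1$ is good.** If adjacent $y,z\in E_1$ had different types, then $p(y)\,y\,z\,p(z)$ would be an odd induced path, contrary to (3). So each component of $E_1$ is covered by the vertices of $T$ of a single type. By (3), this is an even cover.

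**$E_2$ is thin.** Let $Q\subseteq E_2$ be a nonempty clique. We find a vertex complete to $Q$. Choose $z\in Q$ with $a=a(z)$ last in the linear order, and let $T_a$ be the set of vertices of $T$ of type $a$.

If $y\in Q$ has an earlier type, then $p(y)$ is adjacent to neither $z$ nor $p(z)$. The path $p(y)\,y\,z\,p(z)$ is not induced, by (3), so $p(z)$ is adjacent to $y$. Thus $T_a$ covers $Q$.

Choose $v\in T_a$ with largest trace on $Q$, and suppose it is not adjacent to some $y\in Q$. The vertex $y$ has a neighbour in $T_a$, and a neighbour $w\in T$ of another type. These two neighbours form an even pair. By (3), $w$ forms an even pair with every vertex of $T_a$, so its trace is comparable with all of theirs. Its trace contains $y$, and hence strictly contains the trace of $v$. By the choice of $v$, it contains the trace of every vertex of $T_a$. So $w$ is complete to $Q$.

The choices of $I$, $T$, $E$ and $E_i$ give $2\omega\cdot\omega\cdot\omega\cdot2=4\omega^3$ good sets with union $C$. ∎

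*Proof of Theorem 1.* By the definition of $h$, every good set is the union of $h(\omega)$ thin sets. Lemmas 5 and 7 give the required partition. By induction on the clique number,
$$\chi(G)\le\prod_{w=2}^{\omega}c\,w^32^w=2^{\omega^2/2+O(\omega\log\omega)}.\qquad∎$$

## 6. Proof of Theorem 2

**Lemma 8.** Let $S$ be an even cover of $C$. Suppose $S$ is partitioned into $2^d$ stable sets, possibly empty, and each vertex of $C$ has neighbours in exactly one of them. Then $C$ is the union of $1+d\omega$ thin sets.

*Proof.* For $d=0$ this follows from $h(1)=1$. For $d>0$, divide the stable sets into two equal families, with unions $S_1,S_2$. Put $C_i=N_C(S_i)$ and $Z=N_{C_2}(C_1)$. The sets $C_1$ and $C_2\setminus Z$ are anticomplete. By induction, it suffices to show that $Z\cap D$ is the union of $\omega$ thin sets for each component $D$ of $C_2$.

Let $Y=N_{C_1}(D)$, and let $X\subseteq S_1$ be a minimal cover of $Y$. Suppose $X$ contains an induced path $x_1x_2x_3x_4$. Join $x_1$ to $x_4$ by an induced path through their private neighbours and $D$. This path is even, and together with $x_1x_2x_3x_4$ it forms an odd hole. So $X$ is a cograph, and is the union of $\omega$ stable sets.

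Fix one of them, $I$. We show that $Z_I=N_D(N_Y(I))$ is thin. For $z\in Z_I$, put $I(z)=N_I(N_Y(z))$, which is nonempty.

If $z,z'\in Z_I$ are adjacent, then $I(z),I(z')$ are comparable. Otherwise choose $x\in I(z)\setminus I(z')$ and $x'\in I(z')\setminus I(z)$, and paths $x\,y\,z$ and $x'\,y'\,z'$ with $y,y'\in Y$. One of the odd paths $x\,y\,y'\,x'$ and $x\,y\,z\,z'\,y'\,x'$ is then induced, a contradiction.

So for each nonempty clique $Q\subseteq Z_I$ there is $x\in I$ such that $Y_x=N_Y(x)$ covers $Q$. The set $V=N_{S_2}(Q)$ also covers $Q$, and is anticomplete to $Y_x$. Every $v\in V$ is adjacent to $x$, since otherwise there is an induced path $x\,y\,z\,v$ with $y\in Y_x$ and $z\in Q$.

As $x$ is anticomplete to $Q$ and there is no $5$-hole, every trace from $Y_x$ is comparable with every trace from $V$. A vertex of $Y_x\cup V$ with largest trace is therefore complete to $Q$. ∎

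*Proof of Theorem 2.* Let $S$ be an even cover of $C$. By Theorem 1, $S$ has a proper colouring with $2^d$ colours, where $d=O(\omega^2)$. We use random isolation, in the spirit of Valiant and Vazirani [10].

Choose $j\in\{1,\dots,d+1\}$ uniformly, and keep each colour class independently with probability $p=2^{-j}$. Suppose $y\in C$ has neighbours in exactly $n$ classes. For the value of $j$ with $2^{j-1}\le n<2^j$, exactly one of these classes is kept with probability $np(1-p)^{n-1}\ge1/8$.

Apply Lemma 8 to the kept classes and the vertices of $C$ with neighbours in exactly one of them. Choose one of the resulting thin sets uniformly. It contains any given vertex of $C$ with probability at least
$$\frac1{8(d+1)(1+d\omega)}=\Omega(\omega^{-5}).$$

Now choose one of the good sets of Lemma 7 uniformly. Keep its thin components, and apply the procedure above to its other components. This gives a random thin set containing each vertex of $G$ with probability $\Omega(\omega^{-8})$. Repeating inside that set at most $\omega$ times gives a random stable set containing each vertex with probability at least $\omega^{-O(\omega)}$. This is the asserted bound. ∎

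## 7. Proof of Theorem 3

**Lemma 9.** Suppose $S$ covers $C$, and every induced path with ends in $S$ and nonempty interior in $C$ has length two. Then $C$ is the union of $\omega(S)$ sets, in each of which every clique has a common neighbour in $S$.

*Proof.* We use induction on $\omega(S)$; the case $S=\emptyset$ is trivial. Choose $Z\subseteq C$ maximal such that:

- every clique of $Z$ has a common neighbour in $S$;
- for each component $B$ of $C\setminus Z$, some $t\in S$ is anticomplete to $B$ and complete to $N_Z(B)$.

Such sets exist, since $N_C(t)$ is one for any $t\in S$.

Let $B,t$ be as above, and suppose some $v\in N_S(B)$ is nonadjacent to $t$. Then $v$ is adjacent to every $y\in N_Z(B)$. Otherwise $t\,y$ would extend through $B$ to an induced $t$–$v$ path of length at least three. So $Z\cup N_B(v)$ satisfies both conditions, with $v$ serving for all new cliques and new components. This contradicts maximality.

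Thus $t$ is complete to $N_S(B)$, and $\omega(N_S(B))<\omega(S)$. Apply induction to each $B$ with the cover $N_S(B)$. The components share $\omega(S)-1$ sets, and $Z$ is one more. ∎

*Proof of Theorem 3.* Take the layers of a connected $4$-holed graph. The sets $L_0,L_1$ have clique number less than $\omega$. For $k\ge2$, Lemma 9 applies to $S=L_{k-1}$ and $C=L_k$, because each path in its hypothesis closes to a hole through earlier layers. Use $\omega$ sets for the even layers and $\omega$ for the odd layers. Induction gives $\chi\le\prod_{w=2}^\omega2w=2^{\omega-1}\omega!$. ∎

## 8. Proof of Theorem 4

We construct a gadget and glue copies of it along cliques. Gluing along cliques was used for a related colouring problem by Charbit, Penev, Thomassé and Trotignon [11]. Chen [12] showed that minimal graphs that are not perfectly divisible can have clique cutsets.

**Lemma 10.** There is a graph $G_1$ with no odd hole and a clique $K$ of size $\omega(G_1)-1\ge1$ with the following property. Every set that induces a perfect graph and meets all maximum cliques of $G_1$ also meets $K$.

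*Proof.* We construct the complement $H$ of $G_1$. Let $m$ be large, and call the two-element subsets of $\{1,\dots,m\}$ *pairs*. For each $i$, list the $m-1$ pairs containing $i$ in some order. Each pair is consecutive with at most four others in these lists. So the pairs can be coloured with five colours, with consecutive pairs coloured differently.

Choose a graph $F$ on the pairs with no edges between different colours, such that every monochromatic set of $\lceil m/10\rceil$ pairs contains an induced $7$-cycle. A random graph of density $1/2$ on each colour class has this property. Indeed, each such set has $\Omega(m^2)$ seven-element subsets that pairwise share at most one element. It therefore fails with probability $e^{-\Omega(m^2)}$, and there are only $e^{O(m\log m)}$ such sets.

Start with disjoint one-vertex sets $Q(i,e)$, for all pairs $e$ and all $i\in e$. Then do the following.

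1. For each induced cycle $e_1\cdots e_7$ of $F$, and each choice of distinct $i_1,\dots,i_7$ with $i_r\in e_r$, add a new vertex to each $Q(i_r,e_r)$. Join these seven vertices in a cycle, in this order. Call this cycle and its edges *special*.
2. For each $e=\{i,j\}$, make $Q(e)=Q(i,e)\cup Q(j,e)$ a clique.
3. For each $i$ and each two consecutive pairs $e,e'$ in its list, add a vertex with neighbourhood $Q(i,e)\cup Q(i,e')$.

Let $K$ be the stable set of vertices added in step 3, so $|K|=m(m-2)$. Let $H_i$ consist of the sets $Q(i,e)$ and the $m-2$ vertices of $K$ added for $i$. It contains no special edge. It is a path on $2m-3$ vertices with alternate vertices replaced by cliques, and so has no hole. The special cycles are induced and pairwise disjoint.

**Maximum stable sets.** A stable set has at most $m-1$ vertices in $H_i$, with equality only if it meets every $Q(i,e)$. Equality cannot hold for two indices $i,j$, since $Q(\{i,j\})$ is a clique. Thus $\alpha(H)\le|K|+1$. For any $i$, this size is attained by $K\setminus H_i$ together with an arbitrary vertex from each $Q(i,e)$.

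Suppose $A$ meets all maximum stable sets and avoids $K$. Then for each $i$ there is a pair $e(i)$ with $Q(i,e(i))\subseteq A$. At least $m/2$ of these pairs are distinct, and at least $m/10$ of those have the same colour. So seven of them induce a cycle in $F$, and $A$ contains a special cycle. The complement of a $7$-cycle is not perfect, so $G_1[A]$ is not perfect.

It remains to show that $G_1$ has no odd hole.

**$H$ has no $5$-hole.** First consider a $5$-hole avoiding $K$. Its nonspecial edges lie in the disjoint cliques $Q(e)$, so no two are consecutive. If there is at most one, all five vertices lie on one special cycle, which is impossible. If there are two, they lie in cliques $Q(e),Q(e')$ joined both by a special edge and by a path of two special edges. The edge makes $e,e'$ adjacent in $F$, while the path makes them nonadjacent, a contradiction.

A $5$-hole cannot contain exactly one vertex of $K$. The two neighbours of that vertex on the hole would belong to pairs of different colours, whereas the edges of $H-K$ preserve colour. If a $5$-hole contains two vertices of $K$, they have a common neighbour. The hole then lies in a single $H_i$, which is impossible.

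**$H$ contains no induced complement of a cycle of length at least seven.** Every edge of such a graph is in a triangle. No special edge is in a triangle: the third vertex cannot be in $K$, so the triangle would have two special edges and would lie on one special cycle.

So the graph would be an induced subgraph of $H$ with its special edges deleted. There, the vertices of each $Q(i,e)$ are adjacent twins, so the graph uses at most one vertex from each. It then has no triangle, a contradiction. ∎

*Proof of Theorem 4.* Let $\kappa=|K|$. Obtain $G_t$ from $G_1$ by replacing every vertex with a clique of $t$ twins, and let $K^t$ be the clique that replaces $K$. Then $G_t$ has no odd hole, $\omega(G_t)=t(\kappa+1)$ and $|K^t|=t\kappa$. Projecting to $G_1$ shows that every perfect induced subgraph meeting all maximum cliques of $G_t$ meets $K^t$.

Suppose every graph with no odd hole is perfectly divisible. Let $f(w)$ be the largest chromatic number of such a graph with clique number at most $w$. Take such a graph $G$, and put $t=\lceil w/(\kappa+1)\rceil$.

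We claim that some perfect induced subgraph of $G$ meets all its cliques of size $t\kappa$. We may assume there is such a clique. Attach a separate copy of $G_t$ to each one, by identifying it with $K^t$. Gluing along cliques creates no new holes or larger cliques. So the resulting graph has no odd hole and has clique number $t(\kappa+1)$. By assumption, some perfect induced subgraph meets all its maximum cliques, and therefore meets every copy of $K^t$. Its intersection with $G$ proves the claim.

It follows that
$$f(w)\le w+f(t\kappa-1),\qquad\text{where}\quad t\kappa-1\le\frac{\kappa}{\kappa+1}\,w+\kappa.$$
Since $\kappa$ is a constant, $f(w)=O(w)$.

However, Erdős [13] showed that for every $\varepsilon>0$ there is a graph, on $n$ vertices say, with girth at least six and no stable set of size $\varepsilon n$. Its complement has no odd hole, has clique number less than $\varepsilon n$, and has chromatic number at least $n/2$. This contradicts $f(w)=O(w)$. ∎
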